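# A Banach space with smooth norms of every finite order and no infinitely differentiable bump function

Claude

*Autonomous unpublished manuscript*

## Introduction

Haydon [11] showed that a supremum of linear forms can be turned into an infinitely differentiable norm when it is accompanied by a suitable map into $c_0$, a "Talagrand operator". The method applies in particular to subspaces of $C(K)$ with $K$ countable and compact. We use it here on a question that is not treated in [11]. If a Banach space admits a $C^k$ norm, or a $C^k$ bump function, for every finite $k$, must it admit one of class $C^\infty$? We answer both forms of the question at once: *there is a separable Banach space which has an equivalent $C^k$ norm for every positive integer $k$, but has no $C^\infty$ bump function.*

General references for this circle of problems are [3, Chapter V], [5] and [8, Chapter 5]. The earlier results on the question are positive. By the work of Deville [2], a space which does not contain $c_0$ and has bump functions of all finite orders has a separating polynomial, and hence a $C^\infty$ bump function. For Orlicz sequence spaces a positive answer follows from the results of Maleev and Troyanski [15]. Spaces with a countable boundary have $C^\infty$ norms by a theorem of Hájek [6]. One step higher in the scale, Hájek and Troyanski [10] showed that a space with a $C^\infty$ norm need not have an analytic one.

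In the first part of the paper we represent certain sequence spaces as quotients of subspaces of $C(K)$, with $K$ countable. The closest earlier result is that of Gasparis [4], who constructed isomorphically polyhedral spaces with $\ell_p$ as a quotient. We need an additional property: finite-dimensional pieces of the quotient can be lifted, and the difference of two liftings factors through a space $\ell_\infty^N$. The construction is modelled on the James–Lindenstrauss spaces [14], and its main estimate uses the point-removal argument of Young [18].

In the second part we take a sequence of such spaces, with quotients of increasing finite smoothness, and link them through these quotients. For any given $k$, the first few links can be removed without changing the topology, and Haydon's theorem then supplies a $C^k$ norm. An infinitely differentiable function, on the other hand, fails locally to detect any of the quotients, and this prevents it from being a bump function.

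All spaces are real and smoothness is meant in the sense of Fréchet. A norm is called $C^k$ if it is so away from the origin. A bump function is a real function with bounded non-empty support. We write $\operatorname{ball}X$ for the closed unit ball of $X$.

We shall use [11, Theorem 1] in the following form. Let $U$ be the open set of pairs $(f,x)\in\ell_\infty\oplus c_0$ for which
$$\max\{\|f\|_\infty,\|x\|_\infty\}<\big\||f|+\tfrac12|x|\big\|_\infty .$$
There is an equivalent lattice norm $N$ on $\ell_\infty\oplus c_0$ which is $C^\infty$ on $U$ and which, near each point of $U$, depends only on finitely many coordinates, none of them zero there.

**Proposition 1.**

1. *If $L$ is a countable locally compact space, every closed subspace of $C_0(L)$ admits an equivalent $C^\infty$ norm.*
2. *If the norm of each space $X_n$ is $C^k$, then the $c_0$-sum of the $X_n$ admits an equivalent $C^k$ norm.*

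*Proof.* For (1), enumerate $L$ as $(t_n)$ and compose $N$ with the map $f\mapsto\big((f(t_n)),(2^{-n}f(t_n))\big)$. Non-zero functions are sent into $U$, since $|f|$ attains its supremum. For (2), compose $N$ with $(x_n)\mapsto\big((\|x_n\|),(\|x_n\|)\big)$. The result is a norm because $N$ is a lattice norm. Near any non-zero point it is a $C^\infty$ function of finitely many non-vanishing terms $\|x_n\|$. ∎

## Quotients of infinitely smooth spaces

**Theorem 1.** *Let $Y$ be a Banach space with a 1-unconditional basis $(e_i)$ such that $\|y+y'\|^2\le\|y\|^2+\|y'\|^2$ for disjointly supported $y,y'$. Let $Y_k$ be the span of $e_1,\dots,e_k$. There exist a countable compact space $K$, a closed subspace $Z$ of $C(K)$, a bounded linear operator $T:Z\to Y$, linear maps $L_k:Y_k\to Z$ and finite sets $D_k\subseteq\operatorname{ball}Y^*$ $(k\ge1)$ with the following properties:*

1. *$\|L_k\|\le1$ and $TL_ky=y$ for $y\in Y_k$;*
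2. *whenever $k<l$ there is a linear map $S_{kl}:\ell_\infty(D_k)\to\ker T$, of norm at most $2$, such that*
$$L_ly-L_ky=S_{kl}\big((\phi(y))_{\phi\in D_k}\big)\qquad(y\in Y_k).$$

The proof begins with a discretization of a familiar kind (compare [19] and [9]).

**Lemma 1.** *Let $V$ be a normed space with a finite or countable algebraic basis $(u_n)_{n\ge1}$. There are $\delta_n>0$ such that the set*
$$G=\{g\in\operatorname{ball}V^*: g(u_n)\in\delta_n\mathbb Z\text{ for all }n\}$$
*satisfies $\|u\|\le3\sup_{g\in G}g(u)$ for all $u\in V$. This set is symmetric, and its members have only finitely many different restrictions to any finite-dimensional subspace.*

*Proof.* Choose $u_n^*\in V^*$ with $u_n^*(u_n)=1$ and $u_n^*(u_j)=0$ for $j<n$, and put $\delta_n=2^{-n}/(3\|u_n^*\|)$. Given $u\neq0$, take $g_0$ of norm $\frac23$ with $g_0(u)=\frac23\|u\|$. Define $g_n=g_{n-1}+t_nu_n^*$, where $|t_n|\le\delta_n$ is chosen so that $g_n(u_n)\in\delta_n\mathbb Z$. The limit $g$ satisfies $\|g-g_0\|\le\frac13$, so $g\in G$ and $g(u)\ge\frac13\|u\|$. The last assertion holds because, for each $n$, only finitely many values $g(u_n)$ are possible. ∎

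*Proof of Theorem 1.* Let $V$ be the linear span of the $e_i$, and let $P_k$ be the basis projections, with $P_0=0$. Lemma 1, applied to $V$ and $(e_i)$, gives a set $D\subseteq\operatorname{ball}Y^*$. The sets $D_k=\{\phi\circ P_k:\phi\in D\}$ form an increasing sequence of finite subsets of $D$.

Define projections on $\ell_\infty(D)$ by $(\Pi_ku)(\phi)=u(\phi\circ P_k)$. They satisfy
$$\Pi_k\Pi_l=\Pi_{\min(k,l)},\qquad \|\Pi_ku\|=\max_{\phi\in D_k}|u(\phi)|.$$
The range $E_k$ of $\Pi_k$ is thus isometric to $\ell_\infty(D_k)$. Put $E=\bigcup_kE_k$ and define $J:V\to E$ by $(Jy)(\phi)=\phi(y)$. Then
$$\tfrac13\|y\|\le\|Jy\|\le\|y\|,\qquad\Pi_kJ=JP_k .$$

The subspace $J[V]$ is closed in $E$: if $Jy_n\to u\in E_k$, then $JP_ky_n\to u$, so $u\in J[Y_k]$. We may therefore apply Lemma 1 to $E/J[V]$. We obtain a symmetric set $G\subseteq\operatorname{ball}E^*$ of functionals vanishing on $J[V]$, with finitely many restrictions to each $E_k$, such that
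$$\operatorname{dist}(u,J[V])\le3\sup_{g\in G}g(u)\qquad(u\in E).\tag{1}$$
For an integer $a\ge0$, let $G_a$ consist of $G$ together with the functionals $u\mapsto\pm u(\phi)$, $\phi\in D_{a+1}$.

Let $Z_0$ be the space of all sequences $z=(z_k)_{k\ge0}$ with $z_0=0$ and $z_k\in E_k$ which are eventually constant, with final value $z_\infty\in J[V]$. For $a<b$ put
$$d_z(a,b)=\sup_{g\in G_a}g(z_b-z_a),$$
and define
$$\|z\|=\sup\Big\{m^{-1/4}\sum_{j=1}^md_z(a_j,b_j):\ m\ge1,\ 0\le a_1<b_1\le a_2<\dots\le a_m<b_m\Big\}.\tag{2}$$
Each sum in (2) is at most $\operatorname{var}z=\sum_k\|z_k-z_{k-1}\|$, and $d_z(k-1,k)=\|z_k-z_{k-1}\|$. So (2) defines a norm. Let $Z$ be the completion of $Z_0$.

On $Z_0$ we set $Tz=J^{-1}z_\infty$. For $y\in Y_k$, let $L_ky$ be the sequence equal to $0$ before the index $k$ and to $Jy$ from $k$ onwards. For $u\in E_k$, let $S_{kl}u$ be the sequence equal to $-u$ at the indices $k,\dots,l-1$ and to $0$ elsewhere. Both numbered assertions of the theorem now follow from $\|z\|\le\operatorname{var}z$. It remains to find $K$ and to prove that $T$ is bounded.

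Give the algebraic dual of $Z_0$ the topology of pointwise convergence. This is metrizable, since $Z_0$ has countable dimension. For $a<b\le\infty$, let $\mathcal A_{ab}$ be the set of forms $z\mapsto g(z_b-z_a)$ with $g\in G_a$. Each $\mathcal A_{ab}$ is finite; for $b=\infty$ this uses the fact that members of $G$ vanish at $z_\infty$.

The countable set $\mathcal A=\{0\}\cup\bigcup\mathcal A_{ab}$ is compact. To see this, consider a sequence of forms given by triples $(g_n,a_n,b_n)$. After passing to a subsequence we are in one of three cases.

- If $a_n\to\infty$, the forms tend to $0$.
- If $a_n$ and $b_n$ are constant, the forms lie in a finite set.
- If $a_n=a$ and $b_n\to\infty$, we may assume that the form $z\mapsto g_n(z_\infty-z_a)$, which belongs to $\mathcal A_{a\infty}$, does not depend on $n$. It is then the limit of the sequence.

Let $K_m$ be the closure of the set of forms $m^{-1/4}\sum_{j\le m}\alpha_j$, where $\alpha_j\in\mathcal A_{a_jb_j}$ and the indices are as in (2). It is a closed subset of a continuous image of $\mathcal A^m$, so it is countable and compact. Since $|\kappa(z)|\le m^{-1/4}\operatorname{var}z$ for $\kappa\in K_m$, the set $K=\{0\}\cup\bigcup_mK_m$ is also countable and compact. By (2), evaluation embeds $Z_0$, and hence $Z$, isometrically in $C(K)$.

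Finally we estimate $T$. Let $z\in Z_0$ have norm at most $1$ and be constant from the index $n\geq1$ onwards. Let $y^*\in\operatorname{ball}Y^*$, and put
$$\omega(a,b)=\|y^*\circ(P_b-P_a)\|^2 .$$
The hypothesis on $Y$ gives, by duality,
$$\omega(a,b)+\omega(b,c)\le\omega(a,c)\le1\qquad(a<b<c).\tag{3}$$

Extend the functional $Jy\mapsto y^*((P_b-P_a)y)$ to $E$ with preservation of norm, and compose the extension with $\Pi_b-\Pi_a$. This gives $\mu_{ab}\in E^*$ such that
$$\mu_{ab}(Jy)=y^*((P_b-P_a)y),\quad\|\mu_{ab}\|\le6\,\omega(a,b)^{1/2},\quad\mu_{ab}\Pi_b=\mu_{ab},\quad\mu_{ab}\Pi_a=0 .$$
Put $\Xi(a,b)=\mu_{ab}(z_b-z_a)$, so that $\Xi(0,n)=y^*(Tz)$.

For $a<b<c$ let $\nu=\mu_{ac}-\mu_{ab}-\mu_{bc}$. Since $\mu_{bc}(z_b-z_a)=0$, we have
$$\Xi(a,c)-\Xi(a,b)-\Xi(b,c)=\nu(z_c-z_a)+\mu_{ab}\big(\Pi_b(z_c-z_b)\big).$$
The functional $\nu$ vanishes on $J[V]$ and has norm at most $18\,\omega(a,c)^{1/2}$. Also $\|\Pi_b(z_c-z_b)\|\le d_z(b,c)$. Using (1), we obtain
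$$|\Xi(a,c)-\Xi(a,b)-\Xi(b,c)|\le54\,\omega(a,c)^{1/2}\big(d_z(a,c)+d_z(b,c)\big).\tag{4}$$

Consider a partition $0=t_0<\dots<t_m=n$ with $m\ge2$. For $1\le j<m$ write
$$\omega_j=\omega(t_{j-1},t_{j+1}),\qquad d_j=d_z(t_{j-1},t_{j+1})+d_z(t_j,t_{j+1}).$$
Treating odd and even $j$ separately for the intervals $(t_{j-1},t_{j+1})$, we see from (3) and (2) that $\sum\omega_j\le2$ and $\sum d_j\le3m^{1/4}$. Hence some $j$ satisfies
$$\frac{\omega_j}2+\frac{d_j}{3m^{1/4}}\le\frac2{m-1}.$$
By (4), deleting this $t_j$ changes $\sum_i\Xi(t_{i-1},t_i)$ by at most $648\,m^{1/4}(m-1)^{-3/2}$. Starting from the partition into unit intervals and deleting points one at a time, we arrive at
$$|y^*(Tz)|\le\sum_{k=1}^n|\Xi(k-1,k)|+648\sum_{m\ge2}m^{1/4}(m-1)^{-3/2}.$$
The last series converges. By (2), the $m$-th largest of the numbers $\|z_k-z_{k-1}\|$ is at most $m^{-3/4}$. So (3) and the Cauchy–Schwarz inequality bound the first sum by $6(\sum_m m^{-3/2})^{1/2}$. Thus $T$ is bounded and extends to $Z$. ∎

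**Corollary 1.** *There is a countable compact space $K$ such that $\ell_2$ is isomorphic to a quotient of a subspace of $C(K)$.*

*Proof.* Take $Y=\ell_2$. The closure of $T[\operatorname{ball}Z]$ contains $\operatorname{ball}Y$, so $T$ is surjective. ∎

## Finite and infinite orders of smoothness

**Theorem 2.** *There is a separable Banach space $X$ with the following properties:*

1. *for every positive integer $k$, $X$ admits an equivalent $C^k$ norm;*
2. *$X$ admits no $C^\infty$ bump function, and hence no equivalent $C^\infty$ norm.*

We first describe the spaces to which Theorem 1 will be applied. Fix a sequence $(w_i)_{i\ge1}$ with values in $\{2^{-r}:r\ge1\}$ which takes each of these values infinitely often. Let
$$\Gamma=\{(p,i):p\ge2,\ i\ge1\},$$
and give the point $\gamma=(p,i)$ the weight $w_\gamma=w_i$. We write $w(B)$ for the total weight of a finite subset $B$ of $\Gamma$ or of $\mathbb N$.

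For an integer $q\ge2$ put
$$M_q(u)=(\max\{|u|-1,0\})^q,\qquad\Phi_q(y)=\sum_{\gamma\in\Gamma}w_\gamma M_q(y_\gamma),$$
$$\|y\|_q=\inf\{t>0:\Phi_q(y/t)\le1\}.$$
Let $H_q$ be the closed span of the unit vectors $e_{p,i}$ in the resulting weighted Orlicz space. These vectors form a 1-unconditional basis of $H_q$.

**Lemma 2.**

1. *For finite non-empty $B\subseteq\Gamma$ we have $\|1_B\|_q=(1+w(B)^{-1/q})^{-1}\le\min\{1,w(B)^{1/q}\}$.*
2. *If $q\le s$ then $\|y\|_q\le2\|y\|_s$.*
3. *If $y,y'$ are disjointly supported then $\|y+y'\|_q^2\le\|y\|_q^2+\|y'\|_q^2$.*
4. *For $q\ge3$, both $\Phi_q$ and the norm of $H_q$ are of class $C^{q-2}$.*

*Proof.* The first assertion is a direct calculation. The second follows from $M_q(u/2)\le M_s(u)$, and the third from $M_q(\lambda u)\le\lambda^2M_q(u)$ for $0\le\lambda\le1$.

For the fourth, note that $y\mapsto\Phi_q(2y)$ is locally bounded on $H_q$. Indeed, if $y_0$ is finitely supported and $\|y-y_0\|_q<\frac14$, convexity gives $\Phi_q(2y)\le\frac12\Phi_q(4y_0)+\frac12$.

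For $0\le j\le q-1$ we have
$$|M_q^{(j)}(u)v_1\cdots v_j|\le q!\,\big(M_q(2u)+M_q(2v_1)+\dots+M_q(2v_j)\big).$$
This is trivial if $|u|\le1$. Otherwise $v=\max\{|u|,|v_1|,\dots,|v_j|\}$ exceeds $1$, and the left side is at most $q!\,v^q\le q!\,M_q(2v)$. Consequently
$$\Lambda_j(y)(h^1,\dots,h^j)=\sum_\gamma w_\gamma M_q^{(j)}(y_\gamma)h^1_\gamma\cdots h^j_\gamma$$
defines a bounded $j$-linear form,\ of norm at most $2^jq!\,(\Phi_q(2y)+j)$. Taylor's formula with integral remainder, applied term by term, shows that $D\Lambda_j=\Lambda_{j+1}$ for $j\le q-3$ and that $\Lambda_{q-2}$ is locally Lipschitz. So $\Phi_q$ is $C^{q-2}$.

When $\Phi_q(y)=1$, convexity gives $D\Phi_q(y)y\ge1$. The implicit function theorem therefore yields the assertion about the norm. ∎

For each $p\ge2$, apply Theorem 1 to the closed span of $(e_{p,i})_{i\ge1}$ in $H_p$, obtaining $Z_p$, $T_p$ and $L_{p,k}$. For a finitely non-zero sequence $z=(z_p)_{p\ge2}$ with $z_p\in Z_p$, put
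$$U_qz=\sum_{p\ge q}T_pz_p .$$
This belongs to $H_q$ by Lemma 2(2). We define $X$ to be the completion of the space of these sequences for the norm
$$\|z\|=\max\Big\{\sup_{p\ge2}2^{-p}\|z_p\|_{Z_p},\ \sup_{q\ge2}2^{-q}\|U_qz\|_q\Big\}.\tag{5}$$
It is separable. We write $X_p$ for the natural copy of $Z_p$ in $X$, equipped with the norm of $X$, and regard $L_{p,k}$ as a map into $X_p$.

To prove assertion (1) of the theorem, fix $k$ and let $s=k+2$. For $q<s$ we have
$$\|U_qz\|_q\le2\sum_{q\le p<s}\|T_p\|\,\|z_p\|_{Z_p}+2\|U_sz\|_s .$$
So omitting the terms with $q<s$ from (5) gives an equivalent norm. In other words,
$$z\longmapsto\big((2^{-p}z_p)_{p\ge2},\ (2^{-q}U_qz)_{q\ge s}\big)$$
extends to an isomorphic embedding of $X$ into
$$\Big(\sum_{p\ge2}Z_p\Big)_{c_0}\oplus\Big(\sum_{q\ge s}H_q\Big)_{c_0}.$$
The first summand is a subspace of $C_0(L)$, where $L$ is a disjoint union of countably many countable compact spaces. The second is a $c_0$-sum of spaces with $C^k$ norms. By Proposition 1, each summand, and then their direct sum, admits a $C^k$ norm. This proves (1).

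For assertion (2) we average functions over random vectors. Let $A$ be a non-empty subset of $\{1,\dots,k\}$, and let $\sigma_i$ be independent uniformly distributed signs. We call
$$\xi(p,k,A)=L_{p,k}\sum_{i\in A}\sigma_ie_{p,i}$$
a *step of type $p$*. Its *mass* is $w(A)$ and its *mesh* is $\max_{i\in A}w_i$. A *walk* is a finite sum of independent steps of distinct types, and its mass is the sum of their masses. Put
$$a_n=4^{-\sqrt n},\qquad b_n=\sum_{j\ge n}a_j\qquad(n\ge0).$$

Since $2^{-q-n/q}\le a_n$ for every $q$, formula (5) and Lemma 2(1) show that every value of a walk of mass at most $2^{-n}$ has norm at most $a_n$. This remains true if the signs are replaced by numbers in $[-1,1]$. They also give, for every $B\subseteq\{1,\dots,k\}$,
$$\Big\|L_{p,k}\sum_{i\in B}c_ie_{p,i}\Big\|\le\min\{1,w(B)^{1/p}\}\qquad(|c_i|\le1).\tag{6}$$
On the other hand, every value $x$ of a walk of mass $1$ satisfies
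$$\|x\|\ge\tfrac14\|U_2x\|_2=\tfrac18 .\tag{7}$$

If $\xi$ is a random vector with finitely many values, we write $F*\xi$ for the function $x\mapsto\mathbb EF(x+\xi)$.

**Lemma 3.** *Let $F$ be a function of class $C^d$ on a Banach space, with $d$ finite. For $j>n$, let $\xi_j$ be a random vector with finitely many values, all of norm at most $a_j$. Put $F_n=F$ and $F_j=F_{j-1}*\xi_j$. For all large $j$, the derivatives of $F_j$ of order at most $d$ are bounded on the ball of radius $b_j$ about $0$.*

*Proof.* Consider the sums $x_{n+1}+\dots+x_j$, where $j>n$ and $x_i$ is a value of $\xi_i$. Since $\sum a_i<\infty$, they form a totally bounded set. The derivatives of $F$ of order at most $d$ are continuous, so they are bounded within some distance $\rho>0$ of its compact closure. Any $j>n$ with $b_j<\rho$ will do. ∎

In the next three lemmas $p$ is fixed. We say that a function $F$ on $X_p$ has *property* $(\mathrm A_n)$ if, for all $\varepsilon,\eta>0$ and all $k_0$, there is a step $\xi=\xi(p,k,A)$ of mass $2^{-n}$ and mesh at most $\eta$, with $\min A>k_0$, such that
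$$|\mathbb EF(\xi)-F(0)|<\varepsilon .$$
The first lemma uses Taylor's formula in the manner of Kurzweil [12] and of Bonic and Frampton [1].

**Lemma 4.** *If $F$ is $C^{p+1}$ on $X_p$, and its derivatives of orders $1,\dots,p+1$ are bounded on $a_n\operatorname{ball}X_p$, then $F$ has $(\mathrm A_n)$.*

*Proof.* Let $C$ bound these derivatives, and let $\varepsilon,\eta,k_0$ be given. Choose $r>n$ with $2^{-r}\le\eta$ and $C2^{-r/p}<\varepsilon/2$. Put $m=2^{r-n}$ and choose an integer $N$ with $mpC/N<\varepsilon/2$. Take disjoint sets $B_1,\dots,B_m$, each consisting of $N$ integers $i>k_0$ with $w_i=2^{-r}$. Let $k$ exceed all these integers, and put $h_i=L_{p,k}e_{p,i}$.

Every bounded $d$-linear form $\Lambda$ on $X_p$ satisfies
$$\sum_{i\le k}|\Lambda(h_i,\dots,h_i)|\le\|\Lambda\| .\tag{8}$$
Indeed, for suitable signs $s_i$ and independent random signs $\sigma_i^l$, the left side equals
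$$\mathbb E\,\Lambda\Big(\sum_i\sigma_i^1h_i,\dots,\sum_i\sigma_i^{d-1}h_i,\ \sum_is_i\sigma_i^1\cdots\sigma_i^{d-1}h_i\Big),$$
and each argument has norm at most $1$ by (6).

We choose $i_j\in B_j$ successively, putting $F_0=F$ and $F_j=F_{j-1}*(\sigma_{i_j}h_{i_j})$. By (8), we can choose $i_j$ so that
$$\sum_{d=1}^p|D^dF_{j-1}(0)(h_{i_j},\dots,h_{i_j})|\le pC/N .$$
Here $\|h_{i_j}\|\le2^{-r/p}$, and all vectors $\sum_{l\le j}c_lh_{i_l}$ with $|c_l|\le1$ lie in $a_n\operatorname{ball}X_p$. Taylor's formula therefore gives
$$|F_j(0)-F_{j-1}(0)|\le pC/N+C2^{-r-r/p}.$$
Summing over $j\le m$, we see that the step with $A=\{i_1,\dots,i_m\}$ is as required. ∎

We show next that a function with bounded second derivative cannot distinguish between two liftings of a step of small mesh. This is where the factorization in Theorem 1 is used. The result is a finite-dimensional relative of the theorems of Wells [17] and Hájek [7] about smooth functions on $c_0$.

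**Lemma 5.** *Given $C,\varepsilon>0$, there is $\eta>0$, depending only on $p$, $C$ and $\varepsilon$, with the following property. Let $F$ be $C^2$ on $X_p$, with $\|DF\|,\|D^2F\|\le C$ on $a_n\operatorname{ball}X_p$. If $\xi(p,k,A)$ has mass $2^{-n}$ and mesh at most $\eta$, then*
$$|\mathbb EF(\xi(p,l,A))-\mathbb EF(\xi(p,k,A))|<\varepsilon\qquad\text{for all }l>k .$$

*Proof.* Let $D_k$ and $S=S_{kl}$ be as in Theorem 1. Since $T_pS=0$, formula (5) shows that $S$ has norm at most $1$ as a map into $X_p$. For $\sigma\in\{-1,1\}^A$ and $t\in[0,1]$ put
$$y(\sigma)=\sum_{i\in A}\sigma_ie_{p,i},\qquad v(\sigma)=(\phi(y(\sigma)))_{\phi\in D_k},$$
$$x_t(\sigma)=(1-t)L_{p,k}y(\sigma)+tL_{p,l}y(\sigma).$$
Then $\|v(\sigma)\|_\infty\le1$, $\|x_t(\sigma)\|\le a_n$ and
$$\frac d{dt}F(x_t(\sigma))=\langle S^*DF(x_t(\sigma)),v(\sigma)\rangle .$$

Fix $t$, and let $\Psi(\sigma)\in\ell_1(D_k)$ be the coordinatewise absolute value of $S^*DF(x_t(\sigma))$. It is enough to bound $\mathbb E\langle\Psi(\sigma),|v(\sigma)|\rangle$ uniformly in $t$. We have $\|\Psi(\sigma)\|_1\le C$. Moreover, if $\sigma$ and $\sigma'$ differ on the set $B$, then (6) gives
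$$\|\Psi(\sigma)-\Psi(\sigma')\|_1\le2C\,w(B)^{1/p}.\tag{9}$$

Let $0<\tau<\frac12$ and $\rho=1-2\tau$. Obtain $\sigma'$ from $\sigma$ by reversing each sign independently with probability $\tau$. We abbreviate the values at $\sigma$ to $\Psi,v$, and those at $\sigma'$ to $\Psi',v'$.

Conditionally on $\sigma$, the coordinate $v'(\phi)$ has mean $\rho v(\phi)$ and variance at most
$$\sum_{i\in A}\phi(e_{p,i})^2\le\max_{i\in A}\|e_{p,i}\|_p^2\le\eta^{2/p}.$$
The first inequality here is the dual form of Lemma 2(3). It follows that
$$\mathbb E\langle\Psi,|v'-\rho v|\rangle\le C\eta^{1/p}.$$
Since $(\sigma,\sigma')$ and $(\sigma',\sigma)$ have the same distribution, we also have
$$\mathbb E\langle\Psi',|v-\rho v'|\rangle\le C\eta^{1/p}.$$
The identity $(1-\rho^2)v=(v-\rho v')+\rho(v'-\rho v)$ now yields
$$\mathbb E\langle\min(\Psi,\Psi'),|v|\rangle\le\frac{2C\eta^{1/p}}{1-\rho^2}.$$
By (9) and Jensen's inequality, $\mathbb E\|\Psi-\Psi'\|_1\le2C\tau^{1/p}$. Therefore
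$$\mathbb E\langle\Psi,|v|\rangle\le2C\tau^{1/p}+\frac{2C\eta^{1/p}}{1-\rho^2}.$$
Choose first $\tau$ and then $\eta$ to make the right side less than $\varepsilon$, and integrate over $t$. ∎

We can now remove from Lemma 4 the bounds on all derivatives beyond the second. The radius in the resulting statement does not depend on $p$, which will be essential.

**Lemma 6.** *If $F$ is $C^{p+1}$ on $X_p$, and $DF$ and $D^2F$ are bounded on $b_n\operatorname{ball}X_p$, then $F$ has $(\mathrm A_n)$.*

*Proof.* Let $C$ bound the two derivatives. Let $\mathcal S$ consist of the zero vector and all steps of type $p$ and mass $2^{-n-1}$. Since $a_{n+1}+b_{n+1}\le b_n$, each function $F*\xi$ with $\xi\in\mathcal S$ has its first two derivatives bounded by $C$ on $b_{n+1}\operatorname{ball}X_p$. We claim that if all these functions have $(\mathrm A_{n+1})$, then $F$ has $(\mathrm A_n)$.

Let $\varepsilon,\eta,k_0$ be given. We may assume that $\eta$ is small enough for Lemma 5 to apply with $C$ and $\varepsilon$. Property $(\mathrm A_{n+1})$ for $F$ gives a step $\xi_1=\xi(p,k,A_1)$ with $\min A_1>k_0$. The same property for $F*\xi_1$ gives a step $\xi_2=\xi(p,l,A_2)$ with $\min A_2>k$. Both have mass $2^{-n-1}$ and mesh at most $\eta$, and, taking them independent,
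$$|\mathbb EF(\xi_1+\xi_2)-F(0)|<2\varepsilon .$$

Apply Lemma 5 to $F*\xi_2$. Replacing $\xi_1$ by $\xi(p,l,A_1)$ changes this expectation by less than $\varepsilon$, so
$$|\mathbb EF(\xi(p,l,A_1\cup A_2))-F(0)|<3\varepsilon .$$
This proves the claim.

If $F$ fails $(\mathrm A_n)$, repeated use of the claim gives functions $F_n=F$ and $F_j=F_{j-1}*\xi_j$ for $j>n$, with $\|\xi_j\|\le a_j$, such that $F_j$ fails $(\mathrm A_j)$. But Lemma 3, with $d=p+1$, shows that Lemma 4 applies to $F_j$ for large $j$. This is a contradiction. ∎

We can now complete the proof of Theorem 2. The remaining argument accumulates many small vectors, much as in Leung's construction of a non-polyhedral Orlicz space [13].

Say that a function $F$ on $X$ has *property* $(\mathrm B_n)$ if, for all $\varepsilon>0$ and all $p_0$, there is a walk $\xi$ of mass $2^{-n}$, using only types greater than $p_0$, such that $|\mathbb EF(\xi)-F(0)|<\varepsilon$. We show that every $C^\infty$ function has $(\mathrm B_0)$.

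Suppose that $F$ has $(\mathrm B_{n+1})$, and that so does $F*\xi$ for every walk $\xi$ of mass $2^{-n-1}$. Choose a walk $\xi$ for $F$, and then a walk $\xi'$ for $F*\xi$ whose types exceed all those of $\xi$, each with error less than $\varepsilon/2$. Their independent sum is a walk of mass $2^{-n}$, with error less than $\varepsilon$. Thus $F$ has $(\mathrm B_n)$.

Consequently, if a $C^\infty$ function $F_0$ fails $(\mathrm B_0)$, there are functions $F_j=F_{j-1}*\xi_j$ such that $F_j$ fails $(\mathrm B_j)$, where each $\xi_j$ is zero or a walk of mass $2^{-j}$. By Lemma 3, with $d=2$, there is some $j$ for which $DF_j$ and $D^2F_j$ are bounded on $b_j\operatorname{ball}X$. For this $j$, Lemma 6 applies to the restriction of $F_j$ to *every* $X_p$. A single step is a walk and $p$ may be arbitrarily large, so $F_j$ has $(\mathrm B_j)$. This is a contradiction.

If $X$ had a $C^\infty$ bump function, then after translation and rescaling we would have a $C^\infty$ function $F$ with $F(0)=1$ and $F(x)=0$ for $\|x\|\ge\frac18$. By (7), $\mathbb EF(\xi)=0$ for every walk of mass $1$, contrary to $(\mathrm B_0)$. ∎

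**Remark.** By the theorem of Hájek and Talponen [9], for each finite $k$ every equivalent norm on $X$ can be approximated by $C^k$ norms, uniformly on bounded sets. Yet no $C^\infty$ function on $X$ tends to infinity with the norm, since such a function would yield a bump function.

Moulis [16] proved that a function of class $C^{2j-1}$ on $\ell_2$ can be approximated by $C^\infty$ functions together with its first $j$ derivatives. Lemma 6 shows that this does not extend to all separable spaces with a $C^\infty$ norm, even for $j=2$ and however many derivatives one is prepared to lose.

**Corollary 2.** *For each integer $k\ge2$ there exist a separable Banach space admitting a $C^\infty$ norm, a ball $B$ in it, and a $C^k$ function $F$ with $DF$ and $D^2F$ bounded on $B$, such that $F$ is not a uniform limit on $B$ of $C^\infty$ functions each having its first two derivatives bounded on $B$.*

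*Proof.* Take $p=k+2$. The space $X_p$ is isomorphic to $Z_p$, so it admits a $C^\infty$ norm by Proposition 1. The function $F(z)=\Phi_p(2T_pz)$ is $C^k$ by Lemma 2. Choose $n$ so that its first two derivatives are bounded on $B=b_n\operatorname{ball}X_p$.

We have $F(0)=0$, while $F=2^{-n}$ at every value of a step of type $p$ and mass $2^{-n}$. By Lemma 6, any $C^\infty$ function $G$ with $DG$ and $D^2G$ bounded on $B$ has $(\mathrm A_n)$. Hence $\sup_B|F-G|\ge2^{-n-1}$. ∎
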